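\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ov}{\overline}

\title[Components of real character varieties]{Components of real character varieties with regular semisimple boundary holonomy}
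\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the connected components of the space of representations in $\PSL_n(\R)$, $n\ge3$, of the fundamental group of a surface of genus at least two, when the boundary holonomies lie in prescribed conjugacy classes with distinct, not necessarily real, eigenvalues. Every topological type contains exactly one component which is not of Hitchin type, and we count those of Hitchin type. For odd $n$, the space is connected if some boundary class has a negative eigenvalue, and has three components otherwise.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topology of real character varieties of surfaces with boundary. For a closed surface of genus at least two, Hitchin~\cite{Hit} proved that the representations in $\PSL_n(\R)$, $n\ge3$, form three connected components if $n$ is odd and six if $n$ is even. Our aim is the corresponding count for an open dense set of boundary conditions.

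Let us state the results. Let $\Sigma$ be a compact connected oriented surface of genus $g\ge2$ with $k\ge1$ boundary loops $c_1,\dots,c_k$. Let $\bar C_1,\dots,\bar C_k$ be conjugacy classes of $\PSL_n(\R)$, $n\ge3$, which are \emph{regular semisimple}, that is, have $n$ distinct complex eigenvalues. Put
\[
 \bar R=\{\,\rho\colon\pi_1(\Sigma)\to\PSL_n(\R)\mid\rho(c_j)\in\bar C_j\,\}.
\]
The relative character variety is the quotient of $\bar R$ by a connected group, so it has the same components.

Let $G$ be the universal cover of $\PSL_n(\R)$ and $Z$ its center. Choose a conjugacy class $C_j\subset G$ over $\bar C_j$, and let $Z_j\subset Z$ be its stabilizer. The obstruction to lifting $\rho$ to $G$ with boundary classes $C_j$ lies in $Z/Z_1\cdots Z_k$. We call it the \emph{topological type} of $\rho$.

A representation is \emph{Fuchsian} if it is the holonomy of a hyperbolic structure with geodesic boundary, composed with an irreducible representation $\PSL_2(\R)\to\PSL_n(\R)$. We say that $\rho$ is of \emph{Hitchin type} if it is joined to a Fuchsian representation by a path along which the boundary holonomies have continuous lifts to $\SL_n(\R)$ without negative eigenvalues. These holonomies may become elliptic, so $\rho$ need not be discrete.

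Finally, call a traceless real matrix $X$ \emph{small} if $X_{ij}=0$ for $i>j+1$, all $X_{i+1,i}$ are positive, and all eigenvalues $\lambda$ satisfy $|\operatorname{Im}\lambda|<\pi$. Let $\nu(\bar C)$ be the number of characteristic polynomials of small matrices $X$ with $\exp X\in\bar C$.

\begin{theorem}\label{thm:main}
For every element of $Z/Z_1\cdots Z_k$, the representations in $\bar R$ which have this topological type and are not of Hitchin type form exactly one connected component. The representations of Hitchin type form exactly
\[
 \sum_{\phi\in\PGL_n(\R)/\PSL_n(\R)}\ \prod_{j=1}^k\nu(\phi\bar C_j\phi^{-1})
\]
further components.
\end{theorem}

\begin{corollary}\label{crl:odd}
Let $n$ be odd, so that $\PSL_n(\R)=\SL_n(\R)$. If some $\bar C_j$ has a negative eigenvalue, then $\bar R$ is nonempty and connected. Otherwise $\bar R$ has three components.
\end{corollary}

We turn to earlier work. For $n=2$, Goldman~\cite{Gol} found the components with hyperbolic boundary holonomy. Mondello~\cite{Mon} treated arbitrary boundary classes with nonzero Euler number, and Ryu and Yang~\cite{RY} treated parabolic ones. Compact groups were studied by Ho and Liu~\cite{HL}. For $n\ge3$, components of Hitchin type were constructed for positive boundary eigenvalues by Fock and Goncharov~\cite{FG} and by Labourie and McShane~\cite{LM}, and for orbifold groups in \cite{ALS}. These works describe particular components and do not enumerate the others. Repeated eigenvalues and genus less than two are not covered by our theorem.

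The proof does not use Higgs bundles. We deform a representation until one nonseparating curve has real eigenvalues, and then replace it by a polygon of flags. This is a real form of the unfolding of Hiroe and Yamakawa~\cite{HY}; a related reduction over $\C$ is due to Mellit~\cite{Mel}. Polygons are analysed by the method of sign vectors and transvections of Shapiro, Shapiro, Vainshtein and Zelevinsky~\cite{SSVZ,Zel}, with the spin invariant used by Alves and Saldanha~\cite{AS}. The main new step is Theorem~\ref{thm:local}, which determines the boundary classes that can keep a polygon positive. A similar question for curves with $n=3$ was answered by Khesin and Shapiro~\cite{KS}.

In what follows, eigenvalues and minors of elements of $G$ are those of their images in $\SL_n(\R)$, and $\{1,z\}$ is the kernel of $G\to\SL_n(\R)$. An element is \emph{loxodromic} if its eigenvalues are real with distinct absolute values. Diagonal matrices with entries $\pm1$ are called \emph{sign matrices}; they act on $G$ by conjugation.

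\section{Bruhat cells and total positivity}

Here we fix notation and collect known facts.

\subsection{Cells and walls}

Let $U,U^-,A\subset G$ be the upper unitriangular, lower unitriangular and positive diagonal subgroups. Let $A^+\subset A$ be the set of elements with strictly decreasing entries. The preimage in $G$ of the monomial matrices is $\widehat W\ltimes A$, where $\widehat W$ is finite. Every $h\in G$ lies in $U\langle h\rangle U$ for a unique $\langle h\rangle\in\widehat W\ltimes A$, whose class in $\widehat W$ we denote by $[h]$. The map $\langle\cdot\rangle$ is multiplicative when the lengths of the permutations add.

The connected set $\{[h]=\kappa\}$ is the \emph{cell} $\kappa$. Open cells and their elements are called \emph{big}, and cells of codimension one are called \emph{walls}. Put
\[
 y_i(s)=\exp(sE_{i+1,i}),\quad r_i(s)=\exp s(E_{i+1,i}-E_{i,i+1}),\quad
 \sigma_i=[y_i(1)],\quad\gamma_i=\sigma_i^2 .
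\]
Then $[y_i(s)]=\sigma_i^{\operatorname{sgn}s}$, $\gamma_i=r_i(\pi)$ and $\gamma_i^2=z$. The element $\gamma_i$ inverts $\sigma_{i\pm1}$ and commutes with the other $\sigma_j$. If $\Gamma\subset\widehat W$ is the diagonal subgroup, the $\gamma_i$ form a basis of $\Gamma/\{1,z\}\simeq\F_2^{n-1}$. Let $\eta$ be the product of the $\sigma_i$ along a reduced word of the longest permutation. Then $\eta\sigma_i=\sigma_{n-i}\eta$ and $\eta^2\in Z$.

The walls of a big cell $\kappa$ are the $\sigma_i^{\pm1}\kappa$. The flow of left multiplication by $y_i(s)$, or by $r_i(s)$, enters $\kappa$ transversally along $\sigma_i^{-1}\kappa$, leaves it along $\sigma_i\kappa$, and is tangent to the other walls. The symmetric statement holds on the right.

A regular semisimple class is transverse to all cells. Indeed, a common conormal vector at $c$ is a nilpotent matrix commuting with $c$.

\begin{lemma}[{\cite[Lemma~5.1]{HY}}]\label{lmm:key}
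Let $c$ be regular semisimple and preserve a partial flag $P$, and let $U_P$ be the unipotent radical of the stabilizer of $P$. Then $u\mapsto ucu^{-1}$ is a diffeomorphism $U_P\to U_Pc$.
\end{lemma}

The statement in \cite{HY} is over $\C$; the real one follows by uniqueness.

\subsection{Positivity}

Points of $G/AU$ are called \emph{oriented flags}. Let $o$ be the base point, and $o^-$ the flag fixed by $U^-$. We use the following standard facts; see \cite{Lus,FG,GLW}.

\begin{enumerate}
\item[(P1)] The products of the $y_i(s)$, $s>0$, along any reduced word of the longest permutation form a semigroup $U^-_+$. It is a component of the set of big elements of $U^-$, and lies in the cell $\eta$. Its closure consists of all products of the $y_i(s)$, $s\ge0$, and meets precisely the walls $\sigma_i^{-1}\eta$. For $\varepsilon\in\{\pm1\}^{n-1}$, let $U^-_\varepsilon$ be the conjugate semigroup formed with the $y_i(\varepsilon_is)$.

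\item[(P2)] A tuple of flags is \emph{positive} if it is $G$-equivalent to
\[
 (o,\ v_1o,\ v_1v_2o,\ \dots,\ v_1\cdots v_lo,\ o^-),\qquad v_1,\dots,v_l\in U^-_\varepsilon .
\]
Positivity is preserved by cyclic permutations and subtuples. It is open and closed among tuples whose cyclically consecutive flags are transverse. If the first flag is oriented, then $\varepsilon$ is well defined; we call it the \emph{sign} at that vertex. Two positive tuples which have a common side, traversed in opposite directions, and the same sign at one end of it, glue to a positive tuple.

\item[(P3)] For oriented flags $x,x'$ put
\[
 \Ext(x,x')=\{\,ho^-\mid ho=x,\ x'\in hU^-_+o\,\}.
\]
If $[c]=\eta$, then $\Ext(o,co)$ is a component of the set of flags transverse to $o$ and $co$. Say that $x''$ lies \emph{between} $x$ and $x'$ if $\Ext(x,x'')\cap\Ext(x'',x')$ is nonempty. This intersection is then $\Ext(x,x')$, and every flag in its closure is transverse to $x''$.

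\item[(P4)] If $X$ is small and a flag $E$ is transverse to $\exp(sX)o$ for all $s\in[s_0,s_1]$, where $s_0<s_1$, then $E\in\Ext(\exp(s_0X)o,\exp(s_1X)o)$.
\end{enumerate}

\section{Polygons}\label{sec:polygons}

This section shows that polygons which are not positive can be deformed into one another. For a tuple of \emph{sides} $h=(h_1,\dots,h_d)\in G^d$ put
\[
 Y(h)=\{\,u\in U^d\mid h_1u_1\cdots h_du_d=1\,\}.
\]
Its points are \emph{polygons}, with vertices $x_l=h_1u_1\cdots h_lu_lo$. A polygon is \emph{regular} if no nonzero traceless matrix preserves all its vertices. This says that the product is a submersion in $u$. Hence a regular polygon can be continued when $h$ is perturbed.

Suppose that $h_{d-1}$ and $h_d$ are big, and translate the vertices by the unique element of $U$ taking the flag of $x_{d-1}$ to $o^-$. Let $v_1,\dots,v_{d-2}\in G$ have the same permutations as $h_1,\dots,h_{d-2}$, and let their product lie in $U^-$. Then $o,v_1o,\dots,v_1\cdots v_{d-2}o,o^-$ are the flags of a polygon if and only if
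\begin{equation}\label{eq:delta}
 \langle v_1\rangle\cdots\langle v_{d-2}\rangle=\langle h_1\rangle\cdots\langle h_d\rangle .
\end{equation}
Indeed, we have to lift the flags to $G/U$, starting from $U$, with successive relative positions $\langle h_l\rangle$. This can be done step by step, and the lift closes up when the product of the relative positions is the prescribed one. That product does not depend on the intermediate lifts, and the lifts $v_1\cdots v_lU$ give the left-hand side. If all sides are big, the flags determine the polygon.

Choose reduced words for $h_1,\dots,h_{d-2}$, with concatenation $(i_1,\dots,i_L)$, and suppose that every letter $1,\dots,n-1$ occurs. Let $\epsilon\in\{\pm1\}^L$. The \emph{chamber} $Y_\epsilon(h)$ consists of the polygons obtained when the $v_l$ are the corresponding segments of a product
\[
 y_{i_1}(s_1)\cdots y_{i_L}(s_L),\qquad\operatorname{sgn}s_j=\epsilon_j .
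\]
These polygons are regular: a matrix preserving the vertices is diagonal and preserves the minimal galleries between them, so it is annihilated by all simple roots. Equation \eqref{eq:delta} splits into
\begin{equation}\label{eq:sign}
 \delta(\epsilon)\coloneqq\sigma_{i_1}^{\epsilon_1}\cdots\sigma_{i_L}^{\epsilon_L}=[h_1]\cdots[h_d]
\end{equation}
and $n-1$ affine equations for the $\log|s_j|$. By triangularity, these have full rank already in the variables of any interval containing all letters. So a chamber is nonempty exactly when \eqref{eq:sign} holds. It is then parametrized by an affine space, which varies continuously with $h$.

If all sides are big, a chamber consists of positive polygons exactly when $\epsilon$ is \emph{constant}, meaning that $\epsilon_j$ depends only on $i_j$. For necessity, let all the $s_j$ but one tend to zero.

A \emph{brick} is a pair $p<q$ of consecutive occurrences of a letter $i$. To \emph{flip} it is to reverse the signs at $p$, at $q$, and at the occurrences of $i\pm1$ between them. The brick is \emph{active} if $\epsilon_p\ne\epsilon_q$. The identity
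\[
 \sigma_i^{-e}\,(\gamma_i^ew\gamma_i^{-e})\,\sigma_i^{-e'}=\sigma_i^e\,w\,\sigma_i^{e'}\,\gamma_i^{-e-e'}\qquad(e,e'=\pm1)
\]
shows that a flip preserves $\delta$ if the brick is active, and multiplies it by $z$ otherwise.

\begin{lemma}\label{lmm:exist}
Equation \eqref{eq:sign} is solvable up to a factor $z$. It is solvable if some letter occurs three times.
\end{lemma}

\begin{proof}
Modulo $z$, the map $\delta$ is affine over $\F_2$. Reversing the sign at the first occurrence of $i$ changes it by $\gamma_i$ times generators belonging to earlier letters. Hence every class modulo $z$ over the given permutation is attained. If two bricks share an end, flipping one changes whether the other is active. So at most two flips multiply $\delta$ by $z$.
\end{proof}

When all sides are big, the \emph{standard word} consists of $n(d-2)$ blocks, which list alternately all odd and all even letters.

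\begin{proposition}\label{prp:polygon}
Let all sides be big and $d\ge5$. The chambers of the standard word with nonconstant $\epsilon$ lie in a single component of $Y(h)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lmm:orbit}, it suffices to realize the flip of an active brick $(p,q)$ by a path. Some interval containing all letters avoids $p$ and $q$, so the chamber has a point with $s_p=-s_q=s$. The part of the product from $p$ to $q$ is then $fwf^{-1}$, where $f=y_i(s)$ and $w$ does not involve the letter $i$.

Move $f$ in the $i$-th subgroup $\SL_2(\R)$, keeping its lower left entry fixed, from $\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}-1&0\\s&-1\end{smallmatrix}\right)$, and lift this path to $G$. Then $\langle f\rangle$ is constant and $fwf^{-1}\in U^-$, so \eqref{eq:delta} gives a path in $Y(h)$. At its end $fwf^{-1}=y_i(-s)\,(\gamma_iw\gamma_i^{-1})\,y_i(s)$, which has the flipped signs.
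\end{proof}

\section{Conjugacy classes in a big cell}\label{sec:local}

We now find the regions of a regular semisimple class which are bounded by walls on one side only.

Let $\calN\subset G$ be the open set of all $\exp X$, where the eigenvalues of $X$ satisfy $|\operatorname{Im}\lambda|<\pi$. It maps homeomorphically onto the set of matrices in $\SL_n(\R)$ without negative eigenvalues. A \emph{block flag} of $c$ is a $c$-invariant partial flag whose graded pieces have dimension at most two. If $[c]=\eta$, call it \emph{exterior} when it has a refinement in $\Ext(o,co)$. Put
\[
 \Omega=\{\,c\in\calN\mid[c]=\eta\text{ and all block flags of $c$ are exterior}\,\}.
\]
This set is invariant under conjugation by $AU$. It is open, because flag manifolds are compact. Recall that the matrices which are not cyclic form a subset of codimension three.

\begin{theorem}\label{thm:local}
Let $C\subset G$ be a regular semisimple class.
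\begin{enumerate}
\item The set $C\cap\Omega$ is nonempty if and only if $C$ contains $\exp X$ with $X$ small. It is then a component of the set of big elements of $C$. The set $\Omega$ is connected and contains all such $\exp X$.
\item Let $c\in\calN\cap\ov\Omega$. If $c$ is big and cyclic, then $c\in\Omega$. If $c$ lies on a wall, this wall is one of the $\sigma_i^{-1}\eta$.
\item Let $O$ be a component of the intersection of $C$ with a big cell $\kappa$. If $\ov O$ meets none of the walls $\sigma_i\kappa$, then $O\subset Z\Omega$.
\end{enumerate}
\end{theorem}

Let $P$ be an exterior block flag of $c$. After conjugation by $U$, its exterior refinement is $o^-$, and
\begin{equation}\label{eq:normal}
 c=vb,\qquad v\in U^-_+,\quad b\in AU\text{ block diagonal}.
\end{equation}
The diagonal blocks of $c$ are positive numbers or matrices
$\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)\left(\begin{smallmatrix}p&x\\0&q\end{smallmatrix}\right)$ with $s,p,q>0$. The latter has determinant $pq$ and trace $p+q+sx$. Hence the elements \eqref{eq:normal} with prescribed characteristic polynomials of the blocks form a connected set.

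A flag $F$ transverse to $P$ induces a line $\ell(F)$ in each two-dimensional piece. A refinement of $P$ is a choice of a line in each such piece, and it is transverse to $F$ when these lines differ from $\ell(F)$. By \eqref{eq:normal}, $c$ turns a vector of $\ell(o)$ by an angle in $(0,\pi)$. The exterior refinements are those whose lines avoid the arcs swept out in this way. If $c$ has no negative eigenvalue, the turning angle, continued to all vectors of the piece, stays below $\pi$.

\begin{lemma}\label{lmm:closed}
Let $c_m\to c$, where $c$ has no negative eigenvalue, and let $P_m\to P$ be exterior block flags of $c_m$. Suppose that $c$ is big or that $P$ is transverse to $o$. Then $P$ has a refinement $uo^-$, $u\in U$, with $co\in u\ov{U^-_+}o$. In particular, $P$ is exterior if $c$ is big.
\end{lemma}

\begin{proof}
First let $P$ be transverse to $o$, and hence to $co$. The lines $\ell(o)$ and $\ell(c_mo)$ converge, and the angles between them stay away from $\pi$. So we can choose exterior refinements $u_mo^-$ whose limit $uo^-$ is transverse to $o$ and $co$. Then $c_mo=u_mv_mo$ with $v_m\in U^-_+$ convergent, as required.

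Now let $c$ be big. We show that $P$ is transverse to $o$. Choose $x$ between $o$ and $co$ and transverse to $cx$; the last condition is Zariski open and holds for $o$. For large $m$, the flag $x$ lies between $o$ and $c_mo$. An exterior refinement $E_m$ of $P_m$ therefore satisfies
\[
 E_m\in\Ext(x,c_mo),\qquad c_mE_m\in\Ext(c_mo,c_mx).
\]
In each piece, the arc from $\ell(x)$ through $\ell(c_mo)$ to $\ell(c_mx)$ has angle less than $\pi$. Let $E'_m$ be a refinement whose lines avoid these arcs. It is joined to $E_m$ by refinements transverse to $x$ and $c_mo$, and to $c_mE_m$ by refinements transverse to $c_mo$ and $c_mx$. Thus $c_mo$ lies between $x$ and $c_mx$, and $E'_m\in\Ext(x,c_mx)$.

The flags $x,co,cx$ are pairwise transverse. So $co$ lies between $x$ and $cx$, and every limit of $E'_m$ lies in the closure of $\Ext(x,cx)$. By (P3), $P$ is transverse to $co$, and hence to $o$.
\end{proof}

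\begin{proof}[Proof of Theorem~\ref{thm:local}]
(1) Let $X$ be small and $P$ a block flag of $\exp X$, hence of $X$. Identify $\R^n$ with $\R[X]$ through the first basis vector. Then $o$ is the filtration by degree and invariant subspaces are ideals, so $P$ is transverse to $o$ and to all $\exp(sX)o$. For $0\le s\le1$ the induced lines move through less than a half-turn. So some refinement of $P$ is transverse to the whole path, and $\exp X\in\Omega$ by (P4).

Suppose that $C$ has no negative eigenvalue. Fix an ordered factorization of its characteristic polynomial into real factors of degree at most two. It defines a block flag $P(c)$ for $c\in C$. The set of $c$ for which $P(c)$ is exterior is open, and by Lemma~\ref{lmm:closed} closed, among the big elements of $C$. If it is nonempty, then by \eqref{eq:normal} it is connected and contains $\exp X$, where $X$ is small with the appropriate eigenvalues. Hence it does not depend on the factorization, and it equals $C\cap\Omega$. We note a consequence:
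\begin{itemize}
\item[$(*)$] a regular semisimple element without negative eigenvalues lies in $\Omega$ as soon as one of its block flags is exterior.
\end{itemize}
The small matrices form a connected set, since they are the $AU$-conjugates of companion matrices with eigenvalues in a strip. Regular semisimple elements are dense in $\Omega$, so $\Omega$ is connected.

(2) Let $c$ be big and cyclic. By Lemma~\ref{lmm:closed}, it has the form \eqref{eq:normal}. Perturb $b$ so that the eigenvalues become distinct and the real ones stay real. The perturbed elements lie in $\Omega$ by $(*)$. Every block flag of the cyclic element $c$ comes from a factorization of its characteristic polynomial, so it is a limit of block flags of the perturbed elements. Lemma~\ref{lmm:closed} gives $c\in\Omega$.

It follows that if $c$ lies on a wall, then all nearby points of the wall lie in $\ov\Omega$. Transversality of $o$ to all complex invariant subspaces is a Zariski open condition. It holds for Hessenberg matrices with nonzero subdiagonal, and these lie in the Zariski closure of the wall because $n\ge3$. So we may assume that it holds for $c$. Now apply Lemma~\ref{lmm:closed} and (P1).

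(3) Write $\kappa=\eta\gamma$ with $\gamma\in\Gamma$, and suppose that $\gamma\notin Z$. Then $\gamma$ inverts some $\sigma_i$, so $\kappa\sigma_i^{-1}=\sigma_{n-i}\kappa$. For $c\in O$ consider the path $r_i(s)cr_i(-s)$ in $C$. At $s=\pi$ it lies in the cell $\gamma_i\gamma_{n-i}\kappa\ne\kappa$. For generic $c$ it leaves $O$ through a wall, since $C$ is transverse to the cells. Along each wall $\sigma_j^{-1}\kappa$, both multiplications are tangent or point strictly inward. So the path leaves through some $\sigma_j\kappa$, a contradiction. After multiplying by a central element, we may assume that $\kappa=\eta$.

Choose $c\in O$ with a maximal invariant flag $P$ transverse to $o$. On the two-dimensional pieces of $P$, the element $c$ has no real eigenvalue, so $\ell(co)\ne\ell(o)$. After conjugation by $U$, the refinement of $P$ by the lines $\ell(co)$ is $o^-$. Then the $U^-$-orbit of $co$ equals its $U_P$-orbit. By Lemma~\ref{lmm:key}, every path in this orbit lifts to $U_Pc\subset C$. Hence the forward flows of the $y_i(s)$ never take $co$ out of the cell $\eta$, as they could only leave through $\sigma_i\eta$. That is, $vc$ is big for all $v\in\ov{U^-_+}$.

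Put $f=\sum E_{i+1,i}$. We have shown that $co$ is transverse to $\exp(-sf)o$ for all $s\ge0$. Apply (P4) and let $s\to\infty$, so that $\exp(-sf)o$ tends to $o^-$. We find that the flag of $co$ is totally nonnegative, that is, lies in the closure of $U^-_+o$.

Let $u$ be the product of the $\exp E_{i,i+1}$ belonging to the two-dimensional pieces. It fixes $o$ and $P$ and preserves total nonnegativity. The flag $uco$ is transverse to both $o$ and $o^-$, so it is totally positive. As $[uc]=\eta$, we get $uco\in U^-_+o$ as an oriented flag. Thus $P$ is exterior. Since $P$ is maximal, \eqref{eq:normal} shows that $c$ has no negative eigenvalue, and $c\in\Omega$ by $(*)$.
\end{proof}

\section{Unfolding of representations}\label{sec:unfolding}

Fix regular semisimple classes $C_1,\dots,C_k\subset G$, and let $R$ be the space of representations $\pi_1(\Sigma)\to G$ with $\rho(c_j)\in C_j$. In this section we relate $R$ to spaces of polygons.

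Put $m=2g-1$. Identifying opposite sides of a $4g$-gon gives generators of $\pi_1(\Sigma)$ with the single relation
\begin{equation}\label{eq:relation}
 a\,c_1\cdots c_k\,b_1\cdots b_m\,a^{-1}\,b_1^{-1}\cdots b_m^{-1}=1 .
\end{equation}
The loops $a$ and $b\coloneqq b_m$ meet once, so they also form the first handle of a standard presentation. We use the same letters for the generators and their images.

\subsection{Smooth points}

Call $\rho$ \emph{smooth} if only scalar matrices commute with it. Near such a point, $R$ is a manifold of the expected dimension.

\begin{lemma}\label{lmm:irreducible}
Let $r\ge2$, $h\ge1$ and $2h+l\ge4$. The variety of representations in $\SL_r(\C)$ of a surface group of genus $h$, with $l$ prescribed regular semisimple boundary classes, is irreducible of the expected dimension.
\end{lemma}

\begin{proof}
We follow Guralnick and Malle~\cite[Theorem~6.5]{GM}. Reduce to finite fields $\F_q$ containing the eigenvalues. By the Frobenius formula, the number of points is
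\[
 |\SL_r(\F_q)|^{2h-1}\prod_j|C_j(\F_q)|\sum_\psi\frac{\psi(c_1)\cdots\psi(c_l)}{\psi(1)^{2h+l-2}},
\]
where $\psi$ runs over the irreducible characters, and $|\psi(c_j)|\le r!$. By \cite[Theorem~1.1]{LS}, $\sum_{\psi\ne1}\psi(1)^{-s}\to0$ as $q\to\infty$ for $s>2/r$. So the sum tends to $1$. Every component has at least the expected dimension, and the Lang--Weil estimate gives the result.
\end{proof}

Consequently, a nonempty Zariski open condition holds on a dense set of smooth points of $R$. Every element of $\SL_n(\C)$ is a commutator, so $(\rho(a),\rho(b))$ takes all values on the complex variety.

\begin{lemma}\label{lmm:lox}
Every component of $R$ contains a smooth point with $\rho(a)$ loxodromic.
\end{lemma}

\begin{proof}
Paths lift to $G$, so we work in $\SL_n(\R)$. The commutant of $\rho$ lies in that of $\rho(c_1)$, and so is a product of fields.

Suppose that it has a nontrivial idempotent. Multiply the free generators of $\pi_1(\Sigma)$ by elements of the corresponding unipotent radical. By Lemma~\ref{lmm:key}, this preserves the boundary classes, and after a conjugation it fixes $\rho(c_1)$. There are at least two generators, so such a deformation can be nontrivial. It then makes the commutant strictly smaller.

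If the commutant is $\C$, then $\rho$ takes values in $\mathrm{U}(1)\cdot\SL_{n/2}(\C)$. By Lemma~\ref{lmm:irreducible}, the representations in this group with the given boundary classes form a connected set. One of them has $\rho(a)=\rho(b)=1$. Keeping $\rho(b)=1$, move $\rho(a)$ to a generic real matrix. This gives a smooth point.

By genericity, we may now assume that $\rho(b)$ is regular semisimple and that no minor of $\rho(a)$ vanishes in a complex eigenbasis of $\rho(b)$. Split $\R^n$ into the invariant lines and planes of $\rho(b)$. We may replace $\rho(a)$ by $\rho(a)rs$, where $r$ rotates the planes and $s$ is a positive scalar on each summand, with $\det s=1$. This preserves the component and smoothness.

Let $l_i$ be the blocks of the middle factor in the block Gauss decomposition of $\rho(a)$. As the ratios $s_i/s_{i+1}$ tend to infinity, the eigenvalues of $\rho(a)rs$ are asymptotic to those of the $s_il_ir_i$. On a plane, $l_i$ is neither complex linear nor antilinear, so its singular values differ. Choose $r_i$ so that $l_ir_i$ is symmetric. Then $\rho(a)rs$ is loxodromic for large ratios.
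\end{proof}

\subsection{The unfolded space}

For $\gamma\in\Gamma$ let $R_\gamma\subset R$ be defined by $\rho(a)\in\gamma A^+$. Insert a variable $u_l\in U$ after each of the $d=2m+k$ letters $c_j,b_i^{\pm1}$ of \eqref{eq:relation}. Let $\calY$ be the space of solutions of the resulting equation, with $(a,c_j,b_i)$ in
\[
 \calZ=\gamma A^+\times C_1\times\dots\times C_k\times G^m .
\]
The fibers of $\calY\to\calZ$ are spaces $Y(h)$, where $a^{\pm1}$ is absorbed into the following side.

The group $U^d$ acts on $\calY$. It multiplies each $b_i$ on the left and on the right and conjugates each $c_j$, and the $u_l$ compensate. The $u_l$ fall into two cycles, one for each side of the curve $a$. Along a cycle the action is $u_l\mapsto v_lu_lv_{l+1}^{-1}$, twisted once by $a^{\pm1}$. By Lemma~\ref{lmm:key}, it is simply transitive on the $u_l$. Hence
\begin{equation}\label{eq:unfolding}
 \calY\simeq U^d\times R_\gamma .
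\end{equation}
The action preserves the vertices of the polygon up to translation. We use \eqref{eq:unfolding} to pass between $\calY$ and $R_\gamma$.

Call $\rho\in R_\gamma$ \emph{generic} if all sides are big, the polygon lies in a chamber of the standard word, and the leading principal minors of $\rho(b)$ are nonzero. Fix $\rho(a)$ and apply Lemma~\ref{lmm:irreducible} to $\Sigma$ cut along $a$. The gluing parameter ranges over a torus, so the complex variety of representations with this value of $\rho(a)$ is irreducible. Genericity is a nonempty Zariski open condition on it, by Lemma~\ref{lmm:exist}. Therefore every point with a regular polygon is a limit of generic points. So is every smooth point of $R$ lying in $R_\gamma$, because $\rho\mapsto\rho(a)$ is a submersion on a dense set of smooth points. Generic points are smooth, since a matrix commuting with $\rho$ preserves all vertices.

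\begin{proposition}\label{prp:flexible}
The points of $\calY$ whose sides are big and whose polygon is regular and not positive map into a single component $K_\gamma$ of $R$.
\end{proposition}

\begin{proof}
Let $\calZ^\circ\subset\calZ$ be the set where all $b_i,c_j$ are big. Over one component of $\calZ^\circ$, the assertion follows from Proposition~\ref{prp:polygon} and the density of generic points. Let $\calZ'$ be obtained by allowing one of the $b_i,c_j$ to lie on a wall. Its complement has codimension at least two, so it is connected. It suffices to find, over each point of $\calZ'$, a regular polygon having three pairwise transverse vertices which are not positive. Indeed, such a polygon extends to a local section.

As $m\ge3$, we can choose three consecutive sides of which the last two are big, and two consecutive big sides among the rest. Choose the variables between the remaining sides so that the latter two sides span a transverse triple which is not positive, and so that the product of all remaining sides is big. This product and the first three sides form a quadrilateral. Its word has length at least $n(n-1)-1>2(n-1)$, so some letter occurs three times. Lemma~\ref{lmm:exist} gives a regular solution.
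\end{proof}

\subsection{Convex representations}

If the polygon of $\rho\in R_\gamma$ is positive, it has a sign at the oriented flag $\rho(w)o$ for every prefix $w$ of \eqref{eq:relation}. These vertices fall into the two cycles above. The \emph{first cycle} is the one containing the ends of the $c_j$.

\begin{definition}
A representation in $R_\gamma$ is \emph{convex} if its polygon is positive, the sign is constant on each cycle, and $\rho(c_j)\in Z\Omega$ for all $j$ once the sign on the first cycle has been made $(-1,\dots,-1)$ by a sign matrix. It is \emph{untwisted} if the two cycles have the same sign. We apply both terms to conjugates as well.
\end{definition}

For a convex representation, $\gamma$ is central. For $\mu\in\Gamma$ the substitution
\begin{equation}\label{eq:twist}
 b_i\mapsto b_i\mu\quad(i\text{ odd}),\qquad b_i\mapsto\mu^{-1}b_i\quad(i\text{ even})
\end{equation}
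then preserves \eqref{eq:relation} and changes the sign on the second cycle by $\mu$. The signs at any two vertices of a positive polygon differ by an element of $\Gamma$. So every convex representation arises from an untwisted one by \eqref{eq:twist}.

\begin{proposition}\label{prp:dichotomy}
Every generic point of $R_\gamma$ is convex or lies in $K_\gamma$.
\end{proposition}

\begin{proof}
Let $\rho\notin K_\gamma$ be generic. Its polygon is positive. If a letter $h$ has sign $\varepsilon$ at its initial vertex, call the walls $\sigma_i^{-\varepsilon_i}[h]$ \emph{accessible}. In terms of the sign $\varepsilon'$ at its terminal vertex, they are the walls $[h]\sigma_i^{-\varepsilon'_i}$. Let $\calZ_0$ be the component of $\calZ^\circ$ under $\rho$.

We claim that $\calZ_0$ has no boundary point $\zeta\in\calZ'$ at which a generator lies on a wall that is accessible for each of its occurrences. Suppose that $\zeta$ is such a point. Number the sides cyclically so that the last two are big at $\zeta$. Choose for each degenerate side a reduced word beginning with the index $i$ of its wall. The positive polygons over $\calZ_0$ with the signs of $\rho$ form a connected family of chambers.

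Set the first parameter of each degenerate side equal to zero. Accessibility says that the remaining signs satisfy \eqref{eq:sign} at $\zeta$, so we obtain a regular polygon over $\zeta$. Continue it to a neighborhood of $\zeta$. The vanishing parameters become small, and their signs are determined by the cells of the sides. Over $\calZ_0$ they are the original signs. Across the wall they are reversed, so there the sign vector is not constant. Thus $\rho\in K_\gamma$, which proves the claim.

Every wall of the cell of $b_i$ bounds $\calZ_0$. Let $\varepsilon$ be the initial sign of $b_i$ and $\varepsilon'$ the terminal sign of $b_i^{-1}$. The walls accessible for these two occurrences are $\sigma_l^{-\varepsilon_l}[b_i]$ and $\sigma_l^{\varepsilon'_l}[b_i]$. The claim gives $\varepsilon=\varepsilon'$, and likewise at the other end.

For $c_j$, make the initial sign $(-1,\dots,-1)$. The accessible walls are then the $\sigma_i[c_j]$, so $c_j\in Z\Omega$ by the claim and Theorem~\ref{thm:local}(3). In particular $[c_j]\in Z\eta=Z\eta^{-1}$, so the terminal sign equals the initial one. These equalities connect all vertices of each cycle. Hence $\rho$ is convex.
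\end{proof}

\section{Connected components}

Cut $\Sigma$ along all the generators, and glue back the two pairs of sides $b_1^{\pm1}$ and $b_2^{\pm1}$ of the resulting polygon. This exhibits a one-holed torus $\Sigma_2\subset\Sigma$ disjoint from a neighborhood $\Sigma_1$ of $a\cup b$. Choose an orientation-preserving homeomorphism which exchanges $\Sigma_1$ and $\Sigma_2$ and preserves each boundary component. It gives a second system of generators, and we mark the corresponding objects with a prime. Thus $a'\subset\Sigma_2$.

\begin{lemma}\label{lmm:handle}
If $\rho$ is a limit of convex representations, with possibly varying boundary classes, then every nonseparating simple closed curve in $\Sigma_2$ has loxodromic holonomy with eigenvalues of one sign.
\end{lemma}

\begin{proof}
Let $\rho$ be convex. By (P2), the translates of its polygon under $\pi_1(\Sigma_2)$ glue to a positive configuration. So $\rho|_{\Sigma_2}$ is a positive framed local system on a torus with marked points on the boundary. By \cite[Theorems~1.13 and 1.14]{FG}, its nonperipheral holonomies are conjugate, up to sign, to totally positive matrices, and their attracting flags form a positive configuration.

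The collar lemma \cite{LZ}, in the form \cite[Corollary~D]{BGLPW}, now applies. If two curves intersect essentially and have eigenvalues $\lambda_1>\dots>\lambda_n>0$ and $\mu_1>\dots>\mu_n>0$, it bounds every $\lambda_i/\lambda_{i+1}$ away from $1$ in terms of an upper bound for $\mu_1/\mu_n$. So the assertion passes to limits.
\end{proof}

\begin{proposition}\label{prp:one}
All the $K_\gamma$ and $K'_\gamma$ are equal to one component $K$ of $R$, and $K$ contains a representation with $\rho(a)=1$.
\end{proposition}

\begin{proof}
We first construct a smooth representation of the surface of genus $g-1$ with boundary classes $C_j$, in which a nonseparating curve has holonomy in $\gamma_1A^+$. Use \eqref{eq:unfolding} for that surface, and choose big sides. By Lemma~\ref{lmm:exist}, equation \eqref{eq:sign} is solvable up to $z$. The substitution \eqref{eq:twist} with $\mu=\gamma_2$ multiplies its right-hand side by $z$, since $\gamma_1\gamma_2=z\gamma_2\gamma_1$. So there is a regular solution.

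Add the handle $\Sigma_1$, with $\rho(b)=1$ and $\rho(a)$ arbitrary, in such a way that the chosen curve is $a'$. We obtain a connected family of smooth points of $R$. The eigenvalues of $\rho(a')$ have both signs, so by Lemma~\ref{lmm:handle} no member is a limit of convex representations. By Proposition~\ref{prp:dichotomy}, the family meets every $K_\gamma$. Thus the $K_\gamma$ coincide, and by symmetry so do the $K'_\gamma$. The member with $\rho(a)=1$ is not a limit of representations which are convex for the second system. So it lies in $K'_{\gamma_1}$.
\end{proof}

We now let the boundary classes vary. Let $\calR$ be the manifold of representations in $\PSL_n(\R)$ together with lifts of the $\rho(c_j)$ to $\calN$. Let $\calR_a\subset\calR$ be the open set where $\rho(a)$ is loxodromic. Let $\calH\subset\calR_a$ consist of the conjugates of convex representations whose signs are all $(-1,\dots,-1)$ and whose chosen lifts lie in $\Omega$.

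The set $\calH$ is open. Up to conjugation and \eqref{eq:unfolding}, it is the family of chambers with $\epsilon=(-1,\dots,-1)$ over
\begin{equation}\label{eq:param}
 a\in A^+,\qquad[b_i]=\eta,\qquad c_j\in\Omega,
\end{equation}
where the right-hand side of \eqref{eq:relation} is replaced by the central element which makes \eqref{eq:sign} true. Hence $\calH$ is connected.

For a Fuchsian representation, the vertices lie in cyclic order on the curve of osculating flags of an invariant rational normal curve. So the polygon is positive and all its signs are equal. We make them $(-1,\dots,-1)$ by a sign matrix. The side $c_j$ cuts off the axis of $c_j$, so the one-parameter group of $\rho(c_j)$ moves $o$ along the curve against the direction of the polygon. Its generator is therefore small, and the representation lies in $\calH$. The same representation lies in $\calH'$.

\begin{proposition}\label{prp:hitchin}
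The closure of $\calH$ in $\calR$ is a component of $\calR$. It is contained in $\calR_a$ and equals the closure of $\calH'$.
\end{proposition}

\begin{proof}
We first show that the boundary of $\calH$ in $\calR_a$ has codimension at least two. The elements $a,b_1,\dots,b_m$ belong to a free basis of $\pi_1(\Sigma)$. Each map $\rho\mapsto(\rho(a),\rho(c_j))$ is a submersion where $\rho|_{\Sigma_2}$ is absolutely irreducible, and this holds outside codimension two as $n\ge3$. So it is enough to consider a point of $\ov\calH\cap\calR_a$ at which each $b_i,c_j$ is big or on a wall, some $b_i$ is big, and all $c_j$ are cyclic.

In the approximating positive polygons, insert a new vertex between the two ends of a side which stays big, keeping the polygons positive. Choose it to converge to a flag transverse to both ends. By (P3), the limit is transverse to all the limit vertices. Using the new vertex as $o^-$ in (P2), we see that the elements $v_l$ converge in the closure of the semigroup. Thus a side can only reach an accessible wall.

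No wall is accessible for both occurrences of $b_i$. No $c_j$ reaches an accessible wall, by Theorem~\ref{thm:local}(2). So all sides are big, and the point lies in $\calH$ by (P2) and Theorem~\ref{thm:local}(2).

It follows that $\ov\calH\cap\calR_a$ is a component of $\calR_a$, and likewise $\ov{\calH'}\cap\calR_{a'}$ is a component of $\calR_{a'}$. By Lemma~\ref{lmm:handle}, the connected set $\ov\calH$ lies in $\calR_{a'}$. It meets $\calH'$, so $\ov\calH\subset\ov{\calH'}\cap\calR_{a'}$. By symmetry $\ov{\calH'}\subset\ov\calH\cap\calR_a$. Hence all these sets coincide, and they are open and closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The representations of one topological type form the image of $R$ for a suitable choice of the lifts $C_j$. Those of Hitchin type are the images of points of $\ov\calH$ and of its conjugates by sign matrices, and they form a union of components of $\bar R$. By Propositions~\ref{prp:one} and \ref{prp:hitchin}, the image of $K$ is not of Hitchin type.

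Consider a component of $R$ other than $K$. By Lemma~\ref{lmm:lox} and Proposition~\ref{prp:dichotomy}, it contains a generic convex representation $\rho$. This arises from an untwisted $\rho_1$ by \eqref{eq:twist}, so $\rho(b)=\rho_1(b)\mu$. Up to a sign matrix, $\rho_1$ gives a point of $\calH\subset\ov{\calH'}$. By Lemma~\ref{lmm:handle} for the second system, the eigenvalues of $\rho_1(a^Nb)$ have one sign for every $N$.

For large $N$, the signs of these eigenvalues are those of the ratios of consecutive leading principal minors of $\rho_1(b)$, and the same holds for $\rho$. So if $\mu\notin Z$, then $\rho(a^Nb)$ has eigenvalues of both signs. In that case $\rho$ is not a limit of representations which are convex for the second system. Since $\rho$ is smooth and $\rho(a')$ is loxodromic, Proposition~\ref{prp:dichotomy} gives $\rho\in K$, a contradiction. Thus $\rho$ is untwisted, and the component is of Hitchin type. This proves the first assertion.

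It remains to count. A representation of Hitchin type comes from $\ov\calH$ for some $\phi\in\PGL_n(\R)/\PSL_n(\R)$ and some choice of classes $D_j\subset\calN$ over $\phi\bar C_j\phi^{-1}$. By Proposition~\ref{prp:hitchin}, the same data serve for its whole component. That component contains generic points, and they come from $\calH$ by (P2) and Theorem~\ref{thm:local}(2). Such a point determines $\phi$, through the $\Gamma$-orbit of its sign. It also determines the $D_j$, since $\Omega$ lies in one cell and so maps injectively to $\PSL_n(\R)$.

For given $\phi$ and $D_j$, the corresponding part of $\calH$ is described by \eqref{eq:param} with $c_j\in D_j\cap\Omega$. By Theorem~\ref{thm:local}(1), it is connected, and it is nonempty exactly when each $D_j$ contains the exponential of a small matrix. Two small matrices with the same characteristic polynomial are conjugate under $AU$. So there are $\nu(\phi\bar C_j\phi^{-1})$ such classes $D_j$.
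\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl:odd}]
Here $Z=\{1,z\}$ and $\PGL_n(\R)=\PSL_n(\R)$. Suppose that $c\in\bar C_j$ has no negative eigenvalue. Its principal logarithm is conjugate to a companion matrix, so $\nu(\bar C_j)=1$. Moreover $c$ lies in the identity component of its abelian centralizer, so $Z_j=1$.

Suppose that $c$ has a negative eigenvalue. Then $\nu(\bar C_j)=0$. As $n$ is odd and $\det c=1$, there is also a positive eigenvalue. Take the involution which is $-1$ on one eigenline of each sign and $1$ on the other invariant lines and planes. Its lift has commutator $z$ with the lift of $c$, so $Z_j=Z$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Orbits of sign vectors}

The following lemma is a version of the orbit theorem of \cite{SSVZ} for groups generated by transvections. We include a short proof in the form we need.

\begin{lemma}\label{lmm:orbit}
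For the standard word with $d\ge5$, any two nonconstant sign vectors with the same $\delta$ are related by flips of active bricks.
\end{lemma}

\begin{proof}
Write sign vectors additively, as elements of $\F_2^L$. Identify a brick $\beta=(p,q)$ with the vector added by its flip, and put $\lambda_\beta(v)=v_p+v_q$. The form $\omega(\beta,\beta')=\lambda_\beta(\beta')$ is alternating. It equals $1$ when the bricks share exactly one end, or have adjacent letters and interlace. The graph on the bricks defined by $\omega$ is connected.

There are $L-(n-1)$ bricks, and they are linearly independent. By the proof of Lemma~\ref{lmm:exist}, the fibers of $\delta$ modulo $z$ are the cosets of their span. On such a coset write $\delta=\delta_0z^{Q}$. Then
\[
 Q(v+\beta)=Q(v)+1+\lambda_\beta(v),
\]
so $Q$ is quadratic with polarization $\omega$.

The letters $1,2$ alternate at least eight times. Their first six bricks form a set $B_0=\{\beta_1,\dots,\beta_6\}$, with $\omega(\beta_i,\beta_j)=1$ exactly when $|i-j|\in\{1,2\}$. Let $E$ be its span. The vectors
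\[
 \beta_1+\beta_2,\quad\beta_4,\quad\beta_2+\beta_4,\quad\beta_2+\beta_4+\beta_6,\quad\beta_5+\beta_6,\quad\beta_3+\beta_5
\]
are obtained from $B_0$ by its transvections, and they form a basis of $E$ whose graph is the Dynkin diagram $E_6$. So $\omega|_E$ is nondegenerate, and the transvections generate $W(E_6)=\mathrm{O}^-_6(\F_2)$. This group is transitive on the nonzero vectors with a given value of the quadratic form.

Say that $v$ is active on a set $B$ of bricks if some brick of $B$ is active. We claim the following for each connected $B\supset B_0$: two vectors which are active on $B$, differ by an element of its span, and have the same $Q$, are related by flips of active bricks of $B$. For $B_0$ this has just been shown, since each coset of $E$ has exactly one vector which is not active on $B_0$, and it can serve as origin.

Suppose that the claim holds for $B$, and add an adjacent brick $\beta$. Let $v,w$ be two vectors as in the claim for $B\cup\{\beta\}$. Flipping $\beta$ if necessary, we make both active on $B$. If $w-v$ lies in the span of $B$, we are done.

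Otherwise choose $v_1$, congruent to $v$ modulo this span, with $\lambda_\beta(v_1)=1$. The space $E\cap\ker\lambda_\beta$ contains a nondegenerate subspace $E'$ of dimension four. On $v_1+E'$, the function $Q$ takes each value at least six times. So there is $v'\in v_1+E'$ with $Q(v')=Q(v)$ such that both $v'$ and $v'+\beta$ are active on $B_0$. By induction, $v$ is related to $v'$ and $v'+\beta$ is related to $w$. As $\beta$ is active at $v'$, the claim follows.

Finally, a sign vector is nonconstant exactly when some brick is active.
\end{proof}

\end{document}
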